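\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Qcal}{\mathcal{Q}}
\newcommand{\Rcal}{\mathcal{R}}
\DeclareMathOperator{\dist}{dist}

\title{{\bf Semi-continuity of the entropy and symbolic extensions for polynomial and semi-algebraic maps}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\renewcommand{\abstractname}{R\'esum\'e}
\begin{abstract}
Nous \'etablissons, sans hypoth\`ese d'int\'egrabilit\'e, la semi-continuit\'e sup\'erieure de l'entropie des applications polynomiales, ainsi que l'existence d'une extension symbolique pour toute application semi-alg\'ebrique continue d'un compact dans lui-m\^eme.
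\end{abstract}

\renewcommand{\abstractname}{Abstract}
\begin{abstract}
We show that the metric entropy of every polynomial map is upper semi-continuous, with no integrability assumption, and that every continuous semi-algebraic self-map of a compact set has a symbolic extension.
\end{abstract}

Keywords: complex dynamics, entropy, symbolic extensions, semi-algebraic maps.

Classification: 32H50, 37A35, 37B40, 14P10.

\section*{{\bf Introduction}}

For a $C^\infty$ self-map $f$ of a compact manifold, the metric entropy $h_\mu(f)$ is an upper semi-continuous function of the invariant probability $\mu$. This theorem of Newhouse \cite{N} rests on the work of Yomdin \cite{Y}, and so on uniform bounds for the derivatives of $f$.

Such bounds already fail for polynomial maps of $\Cc^k$, whose extension to $\Pp^k$ may have a non-empty indeterminacy set $I$. For a dominant meromorphic map of a compact complex manifold, De Th\'elin \cite{dT} proved that $\limsup h_{\mu_n}(f)\le h_\mu(f)$ when $\mu_n\to\mu$ and
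$$(H):\qquad \int\log\dist(x,I)\,d\mu_n\longrightarrow\int\log\dist(x,I)\,d\mu>-\infty .$$
Integrability conditions of this type are standard in the ergodic theory of meromorphic maps (see \cite{dTV} and \cite{LZ}). Our first aim is to show that, for polynomial maps, Newhouse's theorem needs no such condition.

We extend the entropy to finite invariant measures by $h_{t\mu}=t\,h_\mu$. Vague convergence means convergence against continuous functions with compact support.

\begin{theorem}\label{thpoly}
Let $f$ be a polynomial self-map of $U=\Rr^k$ or $\Cc^k$, or more generally a regular self-map of a real or complex quasi-projective variety $U$. There is a constant $C$ with the following property. If a sequence $(\mu_n)$ of invariant probabilities converges vaguely to $\mu$, then $\mu$ is invariant and
$$\limsup_{n\to+\infty}h_{\mu_n}(f)\le h_\mu(f)+C\,(1-\mu(U)).$$
In particular, the entropy is upper semi-continuous on the set of all invariant probabilities.
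\end{theorem}

The map need not be proper or dominant, and $U$ may be singular. It follows for instance that $f$ has a measure of maximal entropy as soon as one maximizing sequence is tight. The term $1-\mu(U)$ is needed, as shown by $(x,t)\mapsto(x^2-2,t)$. So is algebraicity. The map $x\mapsto x^2\sin x$ has invariant probabilities $\nu_n$ of entropy at least $n$, and $(1-\frac1n)\delta_0+\frac1n\nu_n$ tends to $\delta_0$.

We deduce Theorem \ref{thpoly} from a result on compact systems with singularities. Let $X\subset\Rr^N$ be a compact semi-algebraic set. A \emph{finite correspondence} on $X$ is a closed semi-algebraic set $\Gamma\subset X\times X$ whose first projection has finite fibres. The shift $\sigma$ acts on its orbit space
$$\Sigma=\{(x_j)\in X^{\Zz}\ :\ (x_j,x_{j+1})\in\Gamma\text{ for all }j\},$$
which we assume to be non-empty. The main example is the graph of a continuous semi-algebraic map, which need not be Lipschitz; then $\Sigma$ is the natural extension. Other examples are piecewise polynomial maps, holomorphic correspondences of projective varieties (see \cite{DS}), and billiards in bounded semi-algebraic domains of any dimension whose boundary is $C^1$ and contains no segment.

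We say that closed sets $X=X_0\supset X_1\supset\dots\supset X_{q+1}=\emptyset$ form an \emph{adapted filtration} if the following holds. For each $(x,y)\in\Gamma$ with $x\in X_i\setminus X_{i+1}$, there are a function $\beta$ and a map $g$, real analytic near $x$ in $\Rr^N$, such that every $(x',y')\in\Gamma$ close to $(x,y)$ satisfies
$$x'\in X_i\iff\beta(x')=0,\qquad\qquad x'\in X_i\ \Longrightarrow\ y'=g(x').$$
There is always such a filtration by semi-algebraic sets of decreasing dimensions (Lemma \ref{filtration}). One should think of $X_1$ as the singular set of the system.

Recall that a \emph{symbolic extension} of $\Sigma$ is a subshift $Y$ on a finite alphabet, with a continuous surjection $\pi:Y\to\Sigma$ commuting with the shifts. Our main theorem is the following.

\begin{theorem}\label{thmain}
Let $\Gamma$ be a finite correspondence and $(X_i)$ an adapted filtration. There is a constant $C\ge0$, depending only on $\Gamma$, such that the function
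$$E(\mu)=h_\mu(\sigma)+C\sum_{i=1}^q\mu(x_0\in X_i)$$
is bounded and upper semi-continuous on the invariant probabilities of $\Sigma$. Moreover, $\Sigma$ has a symbolic extension $\pi:Y\to\Sigma$ such that, for every $\mu$, the supremum of the entropies of the invariant lifts of $\mu$ to $Y$ is $E(\mu)$.
\end{theorem}

So the entropy is upper semi-continuous at every measure that gives no mass to $X_1$, and the extension adds no entropy to these measures. In general, the entropy can only drop in the limit in proportion to the mass that moves to deeper strata. This does happen, for example for $(x,t)\mapsto(2|x|-t,t)$ on $\{|x|\le t\le1\}$.

Finite entropy, which is classical in the semi-algebraic setting (see \cite{G}), does not imply the existence of a symbolic extension: there are $C^1$ diffeomorphisms without one \cite{DN}. Symbolic extensions exist for $C^\infty$ maps \cite{BFF}. For $C^r$ maps with $r>1$ they were obtained on the interval in \cite{DM}, on surfaces in \cite{B2}, and recently in all dimensions (see \cite{LY} and \cite{DNb}). For maps with singularities, the closest results that we know concern piecewise affine maps: Buzzi's bounds in terms of the multiplicity entropy \cite{Bz}, and Burguet's symbolic extensions for piecewise affine maps of the plane \cite{B1}. In all these results the derivative is bounded.

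Theorem \ref{thmain} also applies to rational maps. We write $\Mcal$ for the set of invariant probabilities that give no mass to $I$.

\begin{corollary}\label{cor}
Let $f$ be a dominant rational self-map of a complex projective manifold $X$, and let $\Gamma_f\subset X\times X$ be its closed graph.
\begin{enumerate}
\item Suppose that the second projection $\Gamma_f\to X$ is finite. Then the orbit space of $\Gamma_f$ has a symbolic extension, and there is a proper algebraic subset $Z$ such that the entropy is upper semi-continuous on $\Mcal$ at every $\mu$ with $\mu(Z)=0$.
\item For any $f$, if $\mu_n\in\Mcal$ converges to $\mu$ and the integrals $\int\log\dist(x,I)\,d\mu_n$ are bounded, then $\limsup h_{\mu_n}(f)\le h_\mu(f)$.
\end{enumerate}
\end{corollary}

The second point recovers the theorem of \cite{dT} in the projective case. We do not treat non-algebraic manifolds, and we do not know whether the orbit space of an arbitrary rational map has a symbolic extension. We also make no attempt to optimize $C$.

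The proof uses neither Pesin theory nor Yomdin's parametrizations. We measure a set of orbits of length $n$ by the $\varepsilon$-entropy, in the sense of Kolmogorov \cite{KT}, of the polynomials in $x_0,\dots,x_{n-1}$ restricted to it. Eroshkin \cite{E} used the growth exponent of such an entropy as a notion of dimension. Here it is the size of the entropy that matters, and it plays the part of the degree in Gromov's bounds. An analytic step at a small scale multiplies it by a factor close to $1$ (Section \ref{sec1}), and an arbitrary step by a bounded factor (Section \ref{sec2}). This gives a local entropy theorem (Section \ref{sec3}). In Section \ref{sec4} we conclude with the theory of Boyle and Downarowicz \cite{BD}, and we lift rational maps to continuous maps of a cone.

\section{Kolmogorov entropy of polynomials}\label{sec1}

Let $S$ be any set. A function $u:S\to\Rr$ is \emph{small} if $|u|\le1/e$. A \emph{family} will always be a finite family of small functions, and $(z,w)$ denotes the union of two families.

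The norm $\|P\|$ of a real polynomial is the sum of the absolute values of its coefficients. For a family $z$, we put
$$B(z)=\{P(z)\ :\ \|P\|\le1\}.$$
This is the convex hull of the monomials $\pm z^\alpha$, and it is stable under products.

For $r\ge1$, let $K_S(z;r)$ be the logarithm of the largest number of elements of $B(z)$ whose mutual uniform distances on $S$ are greater than $e^{-r}$. This quantity is non-decreasing in $S$, $z$ and $r$, and we set $K_\emptyset=0$. We omit $S$ when it is clear.

A maximal $e^{-r}$-separated set is an $e^{-r}$-net. Since $2e^{-r-1}<e^{-r}$, it follows that for a finite union $S=\bigcup S_i$,
\begin{equation}\label{union}
K_S(z;r)\le\sum_iK_{S_i}(z;r+1).
\end{equation}

Most of our upper bounds come from the next lemma.

\begin{lemma}\label{transfer}
Let $z,z'$ be two families, and let $v_1,\dots,v_d$ be functions bounded by $M\ge1$. Suppose that each monomial in $z'$ is within $e^{-r-2}$ of a function $\sum v_i\varphi_i$ with $\varphi_i\in B(z)$. Then
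$$K(z';r)\le d\,K\big(z;r+2+\log(dM)\big).$$
\end{lemma}

\begin{proof}
By convexity, the assumption holds for all elements of $B(z')$. Replace each $\varphi_i$ by the nearest point of an $e^{-r-2}/(dM)$-net of $B(z)$. The total error is at most $2e^{-r-2}$. Two elements of $B(z')$ that give the same $d$ points of the net are thus within $4e^{-r-2}<e^{-r}$ of each other.
\end{proof}

Take $z$ empty, so that $B(z)=[-1,1]$, and take for the $v_i$ the monomials in $z'$ of degree at most $r+2$. If $z'$ has $N$ members, then $d\le(r+3)^N$ and we obtain Kolmogorov's bound
\begin{equation}\label{initial}
K(z';r)\le C_N\,r^{N+1}.
\end{equation}

In the other direction, $K$ bounds the number of separated points. It is important that the required value of $r$ is only linear in the size of the family.

\begin{lemma}\label{points}
Let $z=(z_1,\dots,z_m)$ be a family and $0<\eta\le1$. Suppose that $S$ contains $T\ge1$ points such that $\max_l|z_l(p)-z_l(p')|\ge\eta$ for any two of them. Then
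$$T\log2\le K(z;r)\qquad\text{for }r\ge4m\eta^{-2}\log(4T).$$
\end{lemma}

\begin{proof}
For each of these points $p$, put $Q_p=1-\frac1m\sum_l(z_l-z_l(p))^2$. This polynomial has norm at most $3$ and takes its values in $[0,1]$ on $S$. It equals $1$ at $p$, and is at most $1-\eta^2/m$ at the other points. With $k=\lceil m\eta^{-2}\log(4T)\rceil$, we get $Q_p^k\le1/(4T)$ at the other points.

To each subset $W$ of the $T$ points we attach $T^{-1}3^{-k}\sum_{p\in W}Q_p^k\in B(z)$. These $2^T$ functions are at mutual distances at least $\frac34T^{-1}3^{-k}>e^{-r}$.
\end{proof}

We now show that analytic functions of very small variables can be added at almost no cost. For a power series $g$, we write $\|g\|_\rho=\sum|g_\alpha|\rho^{|\alpha|}$.

\begin{lemma}\label{analytic}
Let $0<\varepsilon<\rho<1$ and $\kappa=\log(1/\rho)/\log(\rho/\varepsilon)$. Let $w,z,u$ be families. Suppose that the members of $z$ are bounded by $\varepsilon$, and that each member of $u$ has the form $g(z)$ with $\|g\|_\rho\le1$. Then
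$$K(w,z,u;r)\le K\big(w,z;(1+\kappa)(r+2)\big).$$
\end{lemma}

\begin{proof}
A monomial in $(w,z,u)$ can be written $w^\alpha G(z)$ with $\|G\|_\rho\le1$. Let $k=(r+2)/\log(\rho/\varepsilon)$. The terms of $G$ of degree greater than $k$ contribute at most $(\varepsilon/\rho)^k=e^{-r-2}$. The other terms form a polynomial of norm at most $M=\rho^{-k}=e^{\kappa(r+2)}$. We apply Lemma \ref{transfer} with $d=1$ and $v_1=M$.
\end{proof}

Finally, cutting a set along the zeros of a function only costs an additive constant in $r$.

\begin{lemma}\label{split}
Let $S=S'\cup S''$ and $0<\gamma<1$. Suppose that a member $\beta$ of the family $z$ satisfies $\beta=0$ on $S'$ and $|\beta|\ge\gamma$ on $S''$. Then
$$K_{S'}(z;r)+K_{S''}(z;r)\le K_S\big(z;r+\log(2/\gamma)\big).$$
\end{lemma}

\begin{proof}
Let $\varphi'$ and $\varphi''$ run over subsets of $B(z)$ that are $e^{-r}$-separated on $S'$ and on $S''$ respectively. The functions $\frac12(\varphi'+\beta\varphi'')$ are in $B(z)$ and are $\frac\gamma2e^{-r}$-separated. We see this on $S'$ when the $\varphi'$ differ, and on $S''$ when they agree.
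\end{proof}

\section{Semi-algebraic functions and Kolmogorov entropy}\label{sec2}

Let $\Gamma$ be a finite correspondence on $X$. After a homothety, we assume that $X\subset[-1/e,1/e]^N$. The goal of this section is the following analogue of B\'ezout's inequality. In the application, $w$ will hold the past of the orbit.

\begin{proposition}\label{bezout}
There is $D\ge1$ such that, for every set $S$, every map $(x,y):S\to\Gamma$, every family $w$ on $S$ and every $r\ge1$,
$$K_S(w,x,y;r)\le D\,K_S(w,x;Dr).$$
\end{proposition}

\subsection{Roots and quotients}

\begin{lemma}\label{root}
Let $z$ be a family and $u$ a small function with $u^d=\sum_{i<d}P_i(z)u^i$, where $\|P_i\|\le M$. Then $K(z,u;r)\le D\,K(z;Dr)$ for $r\ge1$, where $D$ depends only on $d$ and $M$.
\end{lemma}

\begin{proof}
By induction on $m$, we have $u^m=\sum_{i<d}P_{m,i}(z)u^i$ with $\sum_i\|P_{m,i}\|\le(1+dM)^m$. For $m>r+2$ we have $|u^m|\le e^{-r-2}$. So Lemma \ref{transfer} applies with the $d$ functions $(1+dM)^{r+2}u^i$.
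\end{proof}

Division is the main difficulty, since the denominator can be arbitrarily small. We sort the points according to the size of the denominator. The number of classes grows with $r$, but we will see that their Kolmogorov entropies add up.

\begin{lemma}\label{quotient}
Let $u$ and $b$ be small functions with $|u|^p\le|b|$, where $p\ge1$. Let $z$ be a family that contains $b$ and $a=bu$. Then, for $r\ge1$,
$$K_S(z,u;r)\le4K_S(z;120\,p\,r).$$
\end{lemma}

\begin{proof}
Put $R=p(r+3)$. Let $n\le R$ be the number of integers $i\ge0$ with $2^i\le R$. For $0\le i<n$, we set
$$S_i=\{e^{-2^{i+1}}<|b|\le e^{-2^i}\}.$$
On the complement $S_\infty$ of these sets, $|b|\le e^{-R}$, so $|u|\le e^{-r-3}$. Lemma \ref{transfer} gives
\begin{equation}\label{deep}
K_{S_\infty}(z,u;r+1)\le K_S(z;r+3).
\end{equation}

Next let $m_i=\lceil R/2^i\rceil$, so that $R\le2^im_i\le2R$. On $S_i$, we have $|u|^m\le e^{-r-3}$ for $m\ge m_i$. For $m<m_i$ we write
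$$u^m=b^{-m_i}\cdot a^mb^{m_i-m},\qquad\text{with }|b|^{-m_i}\le e^{4R}\text{ on }S_i.$$
Lemma \ref{transfer}, with $d=1$ and $v_1=b^{-m_i}$, gives
\begin{equation}\label{level}
K_{S_i}(z,u;r+1)\le K_{S_i}(z;T),\qquad\text{where }T=5R.
\end{equation}

We claim that
\begin{equation}\label{superadd}
\sum_{i<n}K_{S_i}(z;T)\le3K_S(z;6T).
\end{equation}
Restrict $i$ to one residue class modulo $3$. For each such $i$, let $\varphi_i$ run over a largest subset of $B(z)$ that is $e^{-T}$-separated on $S_i$ (take $\varphi_i=0$ if $S_i$ is empty). With $k_i=\lceil T/2^i\rceil$, consider
$$\varphi=\frac1n\sum_ib^{k_i}\varphi_i\in B(z).$$
Take two distinct choices $(\varphi_i)$ and $(\varphi_i')$, and let $i$ be the largest index at which they differ. On $S_i$ we have $|b|^{k_i}\ge e^{-4T}$, whereas $|b|^{k_{i-3l}}\le e^{-8^lT}$ for $l\ge1$. At a point of $S_i$ where $|\varphi_i-\varphi_i'|>e^{-T}$, this gives
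$$n\,|\varphi-\varphi'|>e^{-5T}-2\sum_{l\ge1}e^{-8^lT}\ge\frac12e^{-5T}.$$
Since $2n\le e^T$, the functions $\varphi$ are $e^{-6T}$-separated on $S$. Summing over the three residue classes proves \eqref{superadd}.

The lemma follows from \eqref{union}, \eqref{deep}, \eqref{level} and \eqref{superadd}, because $6T=30p(r+3)\le120pr$.
\end{proof}

\subsection{Proof of Proposition \ref{bezout}}

We use the following standard facts (see Chapters 2 and 9 of \cite{BCR}).
\begin{itemize}
\item The graph of a semi-algebraic function lies in an algebraic hypersurface.
\item (\L ojasiewicz) If $g,h$ are continuous semi-algebraic functions on a compact semi-algebraic set, and $h$ vanishes wherever $g$ does, then $|h|^p\le M|g|$ for some $p$ and $M$. In particular, continuous semi-algebraic functions are H\"older on compact sets.
\item A continuous semi-algebraic function on a closed semi-algebraic subset of $\Rr^N$ has a continuous semi-algebraic extension to $\Rr^N$.
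\item A semi-algebraic subset of $X$ has a finite partition into semi-algebraic analytic submanifolds, over each of which $\Gamma$ is a finite disjoint union of graphs of analytic semi-algebraic maps. Any finite semi-algebraic partition of $X$ is refined by a semi-algebraic triangulation.
\end{itemize}

Let $\Acal$ be the set of bounded functions $u:\Gamma\to\Rr$ for which there are $\lambda>0$ and $D\ge1$ such that $\lambda u$ is small and
$$K_S\big(w,x,\lambda u(x,y);r\big)\le D\,K_S(w,x;Dr)$$
for all $S$, $(x,y)$, $w$ and $r$ as in the proposition. By Lemma \ref{root} with $d=1$, every $\lambda$ for which $\lambda u$ is small then works, with another $D$. Since $w$ is arbitrary, we can add finitely many elements of $\Acal$ one after the other, and the constants multiply. So it is enough to show that the coordinates of $y$ are in $\Acal$.

The set $\Acal$ has the following three properties.
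\begin{enumerate}
\item[(a)] It is an algebra, it contains the coordinates of $x$, and it contains every function that satisfies a monic equation with coefficients in $\Acal$. This follows from Lemma \ref{root}, after rescaling.
\item[(b)] If $u$ agrees at each point with one of finitely many elements of $\Acal$, then $u\in\Acal$. This follows from \eqref{union}.
\item[(c)] If $b$ and $bu$ are in $\Acal$ and $|u|^p\le M|b|$ for some $p\ge1$ and $M$, then $u\in\Acal$. This follows from Lemma \ref{quotient}, after rescaling first $b$ and then $u$.
\end{enumerate}

\begin{lemma}\label{closure}
If $F:\Rr^m\to\Rr$ is continuous and semi-algebraic, and $u\in\Acal^m$, then $F(u)\in\Acal$.
\end{lemma}

\begin{proof}
We use induction on $m$, the case $m=0$ being clear. There is an identity
$$b\,F^d+b_{d-1}F^{d-1}+\dots+b_0=0$$
on $\Rr^m$, where the coefficients are polynomials and $b\not\equiv0$. The function $bF$ satisfies a monic equation with polynomial coefficients, so $b(u)F(u)\in\Acal$ by (a). If $b$ is constant, we are done.

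Otherwise, write $t=(t',t_m)$ for the variable in $\Rr^m$. By (a) we may make a linear change of variables. After dividing by a constant, we can then assume that $b$ is monic of degree $k\ge1$ in $t_m$. Let $\xi_1(t')\le\dots\le\xi_k(t')$ be the real parts of the complex roots of $b(t',\cdot)$. They are continuous semi-algebraic functions on $\Rr^{m-1}$, and
$$\min_l|t_m-\xi_l(t')|^k\le|b(t)|.$$

By induction, the functions $F(u',\xi_l(u'))$ are in $\Acal$. At each point of $\Gamma$, choose an index $l$ that minimizes $|u_m-\xi_l(u')|$, and put $v=F(u',\xi_l(u'))$. Then $v\in\Acal$ by (b). As $u$ is bounded and $F$ is H\"older on compact sets, we have
$$|F(u)-v|^p\le M|b(u)|$$
for some $p$ and $M$. Both $b(u)$ and $b(u)(F(u)-v)$ are in $\Acal$. Property (c) gives $F(u)-v\in\Acal$, and so $F(u)\in\Acal$.
\end{proof}

To finish the proof of the proposition, triangulate $X$ so that, over each open simplex, $\Gamma$ is a finite union of graphs of continuous semi-algebraic maps. Consider the cluster set of one of these maps at a boundary point of its simplex. It is a decreasing intersection of compact connected sets, hence connected. It also lies in a fibre of $\Gamma$, which is finite. So it is a single point.

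Each of these maps therefore extends continuously to the closed simplex, and then to a continuous semi-algebraic map $F_l:\Rr^N\to\Rr^N$. At each point of $\Gamma$, $y$ is one of the finitely many $F_l(x)$. By Lemma \ref{closure} and (b), the coordinates of $y$ are in $\Acal$. \qed

\section{A local entropy theorem for finite correspondences}\label{sec3}

We first check that adapted filtrations exist.

\begin{lemma}\label{filtration}
Every finite correspondence has an adapted filtration by semi-algebraic sets with $\dim X_{i+1}<\dim X_i$.
\end{lemma}

\begin{proof}
Suppose that $X_i$ is constructed. Partition it into analytic submanifolds over which $\Gamma$ is a disjoint union of analytic graphs. Let $X_{i+1}$ be the closure of the union of the pieces of dimension less than $\dim X_i$ and of the frontiers of all the pieces. Then $\dim X_{i+1}<\dim X_i$. Near a point of $X_i\setminus X_{i+1}$, the set $X_i$ coincides with one piece. We take for $\beta$ the sum of the squares of local equations of this piece, and for $g$ a local analytic extension of the branch through $(x,y)$.
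\end{proof}

Now fix any adapted filtration. Let $c(x)$ be the largest $i$ with $x\in X_i$. For an invariant probability $\nu$ of $\Sigma$, we put
$$c(\nu)=\int c(x_0)\,d\nu=\sum_{i=1}^q\nu(x_0\in X_i).$$
The next theorem bounds the entropy that a fixed partition misses by the drop of $c$. An estimate of this form, with a Lyapunov exponent in place of $c$, was introduced in \cite{DM}.

\begin{theorem}\label{local}
There is $C\ge0$, depending only on $\Gamma$, with the following property. For every invariant probability $\mu$ and every $\delta>0$, there is a finite partition $\Qcal$ of $\Sigma$, whose atoms have boundaries of $\mu$-measure zero, such that
$$h_\nu(\sigma)\le h_\nu(\sigma,\Qcal)+C\big(c(\mu)-c(\nu)\big)+\delta$$
for all invariant probabilities $\nu$ close enough to $\mu$.
\end{theorem}

\begin{proof}
We use the maximum norm on $\Rr^N$ and $\Rr^{2N}$. Subsets of $X$ and of $\Gamma$ are viewed as subsets of $\Sigma$ through $x_0$ and $(x_0,x_1)$. For a partition $\Pcal$, we write $\Pcal^n=\bigvee_{j<n}\sigma^{-j}\Pcal$. It is enough to obtain the inequality with a fixed multiple of $\delta$.

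\medskip
{\bf Step 1: construction of $\Qcal$.}
\medskip

Choose compact sets $\Lambda_i\subset\{(x,y)\in\Gamma:c(x)=i\}$ whose union $\Lambda$ satisfies $\mu(\Lambda)>1-\delta$.

By compactness and the Cauchy estimates, there is $\rho\in(0,1)$ with the following property. For each $p=(\xi,\zeta)\in\Lambda_i$ there are power series $\beta_p$ and $g_p$ without constant term, such that $\|\beta_p\|_\rho\le1$ and each component of $g_p$ has $\|\cdot\|_\rho\le\frac12$. Moreover, every $(x,y)\in\Gamma$ within $\rho$ of $p$ satisfies $c(x)\le i$ and
\begin{equation}\label{branch}
c(x)=i\iff\beta_p(x-\xi)=0\ \Longrightarrow\ y=\zeta+g_p(x-\xi).
\end{equation}

Take $\varepsilon\le\rho/4$, smaller than the mutual distances of the $\Lambda_i$, and so small that the number $\kappa$ of Lemma \ref{analytic} satisfies
$$(1+2\kappa)^{N+2}\le e^{\delta/2}.$$

Cover $\Lambda$ by finitely many open balls centred on $\Lambda$, and complete them to a finite cover of $\Gamma$ by balls centred on $\Gamma$. We choose the radii at most $\varepsilon$, and such that the spheres have $\mu$-measure zero. Removing from each ball the previous ones gives the partition $\Qcal$. For an atom $a$, we denote by $(\xi_a,\zeta_a)$ the centre of its ball. We call $a$ \emph{inner} if it comes from the cover of $\Lambda$, and we then write $\beta_a,g_a$ for the series attached to its centre.

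Define $\iota=i$ on the inner atoms centred on $\Lambda_i$, and $\iota=q+1$ on the other atoms. Then $c\le\iota$, with equality on $\Lambda$. So $\int\iota\,d\mu\le c(\mu)+(q+1)\delta$. Let $W=\{c<\iota\}$. Since $\iota$ is continuous $\mu$-almost everywhere, for $\nu$ close to $\mu$ we have
\begin{equation}\label{wild}
\nu(W)\le\int(\iota-c)\,d\nu\le c(\mu)-c(\nu)+(q+2)\delta .
\end{equation}
We fix such a $\nu$.

\medskip
{\bf Step 2: growth of the Kolmogorov entropy along the orbits.}
\medskip

As in \cite{N} and \cite{dT}, we test the entropy on a partition $\Pcal=\{P_0,\dots,P_s\}$ of $X$ in which $P_1,\dots,P_s$ are compact. Let $\eta\in(0,1]$ be a lower bound for the mutual distances of these $s$ sets.

Fix $\gamma\in(0,1)$. Let $G_\gamma\subset W$ be the set of points that lie in an inner atom $a$ and satisfy $0<|\beta_a(x_0-\xi_a)|<\gamma$. Let $\Rcal$ be the partition generated by $\Qcal$, $G_\gamma$ and $P_0$. Choose $r_0\ge1$ such that
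$$(1+\kappa)\big(r+2+\log(2/\gamma)\big)\le(1+2\kappa)r\qquad\text{for }r\ge r_0 .$$

Let $A$ be an atom of $\Rcal^n$, and let $a_0,\dots,a_{n-1}$ be the atoms of $\Qcal$ that it visits. On $A$, the $N$ coordinates of $z_j=x_j-\xi_{a_j}$ are bounded by $\varepsilon$. For $S\subset A$ and $j<n$, we define
$$\Phi_j(S)=\int_{r_0}^{+\infty}K_S(z_0,\dots,z_j;r)\,\frac{dr}{r^{N+3}} .$$
By \eqref{initial}, $\Phi_0(A)\le C_N$. Note that replacing $r$ by $Dr$ in $K_S$, with $D\ge1$, multiplies this integral by at most $D^{N+2}$.

Let $j\le n-2$, and cut $S\subset A$ into $S'=S\setminus\sigma^{-j}W$ and $S''=S\cap\sigma^{-j}W$. We claim that
\begin{align}
\Phi_j(S')+\Phi_j(S'')&\le e^{\delta/2}\,\Phi_j(S),\label{e1}\\
\Phi_{j+1}(S')&\le e^{\delta/2}\,\Phi_j(S'),\label{e2}\\
\Phi_{j+1}(S'')&\le e^{C}\,\Phi_j(S''),\label{e3}
\end{align}
where $C\ge0$ depends only on $\Gamma$.

The first two inequalities are trivial if $S'$ is empty. Otherwise $a_j$ is inner, and $\sigma^j(A)$ is disjoint from $G_\gamma$. The function $\beta=\beta_{a_j}(z_j)$ is bounded by $\varepsilon/\rho\le\frac14$, so it is small. It vanishes on $S'$, and $|\beta|\ge\gamma$ on $S''$. We add $\beta$ to the family, apply Lemma \ref{split}, and remove $\beta$ by Lemma \ref{analytic}. By the choice of $r_0$, this gives \eqref{e1}.

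On $S'$, \eqref{branch} gives
$$z_{j+1}=(\zeta_{a_j}-\xi_{a_{j+1}})+g_{a_j}(z_j).$$
The point $x_{j+1}$ is within $\varepsilon$ of both $\zeta_{a_j}$ and $\xi_{a_{j+1}}$, so the constant term is at most $2\varepsilon\le\frac12$. Hence Lemma \ref{analytic} applies and gives \eqref{e2}.

For \eqref{e3}, we add successively $x_j=z_j+\xi_{a_j}$, then $x_{j+1}$, then $z_{j+1}=x_{j+1}-\xi_{a_{j+1}}$. The second operation is handled by Proposition \ref{bezout}. Each of the other two is handled by $N$ applications of Lemma \ref{root} with $d=1$ and $M=2$. The constants depend only on $\Gamma$, and the claim is proved.

These inequalities combine into
$$\Phi_{j+1}(S')+e^{-C}\Phi_{j+1}(S'')\le e^\delta\,\Phi_j(S).$$
For $J\subset\{0,\dots,n-2\}$, let $A_J$ be the set of points of $A$ whose visits to $W$ up to time $n-2$ occur exactly at the times in $J$. By induction on $j$, we obtain
\begin{equation}\label{sum}
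\sum_Je^{-C|J|}\,\Phi_{n-1}(A_J)\le C_N\,e^{\delta n}.
\end{equation}

\medskip
{\bf Step 3: back to the metric entropy.}
\medskip

Let $T_J\le(s+1)^n$ be the number of atoms of $\Pcal^n$ that meet $A_J$, and choose a point of $A_J$ in each of them. The times of the visits to $P_0$ are the same for all points of $A$. So two of the chosen points lie, at some time $j<n$, in two different sets among $P_1,\dots,P_s$. They are thus $\eta$-separated by the family $(z_0,\dots,z_{n-1})$, which has $nN$ members.

Put $r_n=r_0+4nN\eta^{-2}\log(4(s+1)^n)=O(n^2)$. By Lemma \ref{points} and the monotonicity of $K$ in $r$,
$$T_J\log2\le K_{A_J}(z_0,\dots,z_{n-1};r_n)\le(N+2)\,r_n^{N+2}\,\Phi_{n-1}(A_J).$$
With \eqref{sum}, this gives
$$\log\sum_Je^{-C|J|}\,T_J\le\delta n+O(\log n),$$
uniformly in $A$.

Recall that $\sum p_k(t_k-\log p_k)\le\log\sum e^{t_k}$ for every probability vector $(p_k)$ and all real numbers $t_k$. We apply this to the conditional probabilities, given $A$, of the intersections of the $A_J$ with the atoms of $\Pcal^n$, taking $t_k=-C|J|$. We then average over $A$. As the mean of $|J|$ is at most $n\nu(W)$, we find
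$$H_\nu(\Pcal^n\,|\,\Rcal^n)\le Cn\,\nu(W)+\delta n+O(\log n).$$
Therefore
$$h_\nu(\sigma,\Pcal)\le h_\nu(\sigma,\Qcal)+H_\nu(\{G_\gamma,G_\gamma^c\})+H_\nu(\{P_0,P_0^c\})+C\nu(W)+\delta .$$

When $\gamma\to0$, the measure of $G_\gamma$ tends to $0$. By the regularity of $\nu$, every finite Borel partition of $X$ is a limit in measure of partitions $\Pcal$ as above with $\nu(P_0)\to0$. Since $h_\nu(\sigma)$ is the supremum of the entropies of the finite partitions of $X$, we get
$$h_\nu(\sigma)\le h_\nu(\sigma,\Qcal)+C\nu(W)+\delta .$$
Together with \eqref{wild}, this proves the theorem.
\end{proof}

\section{Proof of the theorems}\label{sec4}

\subsection{Proof of Theorem \ref{thmain}}

We have $E(\nu)=h_\nu(\sigma)+Cc(\nu)$. Theorem \ref{local} says that, for $\nu$ close to $\mu$,
\begin{equation}\label{envelope}
E(\nu)\le h_\nu(\sigma,\Qcal)+Cc(\mu)+\delta .
\end{equation}
The function $\nu\mapsto h_\nu(\sigma,\Qcal)=\inf_n\frac1nH_\nu(\Qcal^n)$ is bounded. It is upper semi-continuous at $\mu$, because the boundaries of $\Qcal$ have $\mu$-measure zero. So $E$ is upper semi-continuous and locally bounded. It is bounded by compactness, and in particular $\Sigma$ has finite topological entropy.

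To construct the extension we use two results about a homeomorphism of finite entropy of a compact metric space.
\begin{itemize}
\item (Downarowicz--Huczek \cite{DH}) It is a factor of a homeomorphism of a zero-dimensional compact metric space, by a map that preserves the entropy of every invariant probability.
\item (Boyle--Downarowicz \cite[Theorem 5.5]{BD}) Suppose that the space is zero-dimensional. Let $(\Pcal_k)$ be a refining sequence of clopen partitions with diameters tending to $0$, and let $h_k(\nu)$ be the entropy of $\nu$ relative to $\Pcal_k$. Let $E$ be a bounded affine function on the invariant probabilities such that every $E-h_k$ is non-negative and upper semi-continuous. Then there is a symbolic extension in which the supremum of the entropies of the lifts of $\nu$ is $E(\nu)$, for every $\nu$.
\end{itemize}

Let $\Sigma'\to\Sigma$ be given by the first result. For invariant probabilities $\mu',\nu'$ of $\Sigma'$, we write $\mu,\nu$ for their images, and we set $E(\nu')=E(\nu)$. This function is bounded, affine, and at least equal to each $h_k$.

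Fix $k$, $\mu'$ and $\delta>0$. Let $\Qcal$ be given by Theorem \ref{local}, and pull it back to $\Sigma'$. Choose $l\ge k$ with $H_{\mu'}(\Qcal\,|\,\Pcal_l)<\delta$. The boundaries have $\mu'$-measure zero, so this inequality persists for $\nu'$ close to $\mu'$. Then \eqref{envelope} gives
$$(E-h_k)(\nu')\le(h_l-h_k)(\nu')+Cc(\mu)+2\delta .$$
The function $(h_l-h_k)(\nu')=\inf_n\frac1nH_{\nu'}(\Pcal_l^n\,|\,\Pcal_k^n)$ is upper semi-continuous. Hence
$$\limsup_{\nu'\to\mu'}(E-h_k)(\nu')\le(h_l-h_k)(\mu')+Cc(\mu)+2\delta\le(E-h_k)(\mu')+2\delta .$$
So $E-h_k$ is upper semi-continuous, and the second result gives a symbolic extension $Y\to\Sigma'$. Since $E(\nu')$ depends only on $\nu$, the composition $Y\to\Sigma$ has the required property. \qed

\subsection{Lifting a rational map to a cone}

Let $X\subset\Rr^N$ be compact and semi-algebraic, and let $\phi$ be a polynomial with $0\le\phi\le1/e$ on $X$. Put $U=\{x\in X:\phi(x)>0\}$. Let $f:U\to X$ be a semi-algebraic map that is locally the restriction of a real analytic map defined on an open subset of $\Rr^N$.

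A finite measure $\nu$ on $U$ is invariant if $f_*\nu=\nu$. It then has a natural extension $\widehat\nu$, of the same entropy, on the space of orbits $\widehat x=(x_j)\in U^{\Zz}$. On this space we define
$$\tau(\widehat x)=\prod_{j\ge1}\phi(x_{-j})^{2^{-j}}\in[0,1].$$

\begin{proposition}\label{cone}
There is a constant $C$ with the following property. Let $(\mu_n)$ be invariant probabilities that converge vaguely on $U$ to an invariant measure $\mu$. Suppose that $\tau>0$ almost everywhere for each $\widehat\mu_n$. Then
$$\limsup_{n\to+\infty}h_{\mu_n}(f)\le h_\mu(f)+C\theta,\qquad\text{where}\quad\theta=\lim_{s\to0}\limsup_{n\to+\infty}\widehat\mu_n(\tau<s).$$
\end{proposition}

\begin{proof}
Consider the cone $\widetilde X=\{(tx,t):x\in X,\ 0\le t\le1\}$ and its closed subset $\widetilde X_1=\{t\phi(x)=0\}$. Define $F=0$ on $\widetilde X_1$, and elsewhere
$$F(tx,t)=(t'f(x),t'),\qquad t'=\sqrt{t\,\phi(x)} .$$
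Since $f$ is bounded, $F$ is a continuous semi-algebraic self-map of $\widetilde X$. Outside $\widetilde X_1$, it is locally the restriction of an analytic map. The set $\widetilde X_1$ is cut out in $\widetilde X$ by the polynomial $(v,t)\mapsto t^{1+\deg\phi}\phi(v/t)$. So $\widetilde X\supset\widetilde X_1\supset\emptyset$ is an adapted filtration. Let $\Sigma$ be the orbit space of $F$.

The numbers $t_j=\tau(\sigma^j\widehat x)$ satisfy $t_{j+1}=\sqrt{t_j\phi(x_j)}$. Thus $\widehat x\mapsto(t_jx_j,t_j)_j$ is an equivariant map to $\Sigma$, and it is injective where $\tau>0$. It sends $\widehat\mu_n$ to a probability $m_n$ of entropy $h_{\mu_n}(f)$. After extracting a subsequence that realizes the upper limit, we may assume that $m_n\to m$.

In $\Sigma$, $t_j=0$ implies $t_{j+1}=0$. By invariance, $m=\theta'\delta_0+m'$, where $\delta_0$ is the Dirac mass at the zero orbit, and $m'$ is carried by the orbits whose $t_j$ are all positive. These orbits avoid $\widetilde X_1$. The sets $\{t_0<s\}$ are open, so $\theta'\le\theta$. Theorem \ref{thmain} now gives
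$$\limsup h_{\mu_n}(f)\le E(m)\le h_{m'}(\sigma)+C\theta .$$

It remains to compare $m'$ with $\mu$. For $m'$-almost every orbit and every $j\ge1$,
$$t_0=t_{-j}^{\,2^{-j}}\prod_{l=1}^j\phi(x_{-l})^{2^{-l}}.$$
By Poincar\'e recurrence, $t_{-j}$ does not tend to $0$, so $t_0=\tau(\widehat x)$. Hence $m'$ is isomorphic to the natural extension of its image $\mu'$ under $x_0$, which is an invariant measure on $U$.

Let $\psi\ge0$ be continuous with compact support in $U$. Let $\chi:[0,1]\to[0,1]$ be continuous and zero near $0$. Then
$$\int\psi(x_0)\chi(t_0)\,dm'=\lim\int\psi(x_0)\chi(t_0)\,dm_n\le\int\psi\,d\mu .$$
Letting $\chi$ increase to $1$ on $(0,1]$, we get $\mu'\le\mu$. The entropy is additive on finite invariant measures, so $h_{m'}(\sigma)=h_{\mu'}(f)\le h_\mu(f)$.
\end{proof}

\subsection{Proof of Theorem \ref{thpoly}}

If $\psi\ge0$ is continuous with compact support, then
$$\int\psi\circ f\,d\mu\le\liminf\int\psi\circ f\,d\mu_n=\int\psi\,d\mu .$$
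So $f_*\mu\le\mu$. The two measures have the same mass, hence $\mu$ is invariant.

Real and complex projective spaces are compact real algebraic submanifolds of some $\Rr^N$. We can therefore write $U=X\setminus Z$, where $Z\subset X$ are compact real algebraic sets. Taking for $\phi$ a small multiple of the sum of the squares of equations of $Z$, we are in the setting of Proposition \ref{cone}. We have to estimate $\tau$.

The function $s\mapsto\min\{\phi(f(x)):\phi(x)\ge s\}$ is positive, non-decreasing and semi-algebraic on $(0,\max\phi]$. As $\max\phi\le1/e$, it is bounded below by a power of $s$. In terms of $\ell=\log\log(1/\phi)$, this means that there is $L\ge1$ with
\begin{equation}\label{speed}
\ell\circ f\le\ell+L\qquad\text{on }U.
\end{equation}

Let $\nu$ be an invariant probability and $M>0$. By the maximal ergodic inequality, outside a set of $\widehat\nu$-measure at most $4L\,\nu(\ell>M)$ we have
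$$\#\{1\le j\le k\ :\ \ell(x_{-j})>M\}\le\frac k{4L}\qquad\text{for all }k\ge1 .$$
Consider such an orbit and $j\ge1$. There is a first integer $p\ge0$ with $\ell(x_{-j-p})\le M$, and it satisfies $p\le(j+p)/(4L)$. So $p\le j/(2L)$, and \eqref{speed} gives $\ell(x_{-j})\le M+j/2$. It follows that
$$\log\frac1\tau=\sum_{j\ge1}2^{-j}e^{\ell(x_{-j})}\le e^M\sum_{j\ge1}\Big(\frac{\sqrt e}2\Big)^j\le5e^M .$$
We have shown that every invariant probability satisfies
$$\widehat\nu\big(\tau<\exp(-5e^M)\big)\le4L\,\nu(\ell>M).$$

Letting $M\to+\infty$, we see that $\tau>0$ almost everywhere. The set $\{\ell<M\}$ is open in $U$, so $\limsup_n\mu_n(\ell>M)\le1-\mu(\ell<M)$. Hence $\theta\le4L(1-\mu(U))$, and Proposition \ref{cone} gives the theorem. \qed

\subsection{Proof of Corollary \ref{cor}}

We view $X$ as a compact real algebraic submanifold of $\Rr^N$.

For the first point, the transpose of $\Gamma_f$ is a finite correspondence. Its orbit space is that of $\Gamma_f$ with time reversed, which affects neither the entropies nor the existence of a symbolic extension. Let $Z$ be a proper algebraic subset outside which the second projection $\Gamma_f\to X$ is an unramified covering. We obtain an adapted filtration by taking $X_1=Z$ and continuing as in Lemma \ref{filtration}.

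Let $\mu_n\to\mu$ in $\Mcal$, with $\mu(Z)=0$. Every limit point of $(\widehat\mu_n)$ in the orbit space is invariant and has marginal $\mu$. Since $\mu(I)=0$, it is carried by true orbits of $f$, so it equals $\widehat\mu$. Theorem \ref{thmain} gives
$$\limsup h_{\mu_n}(f)\le\limsup E(\widehat\mu_n)\le E(\widehat\mu)=h_\mu(f).$$

For the second point, we may assume that $I\ne\emptyset$, by Theorem \ref{thpoly}. The bound on the integrals implies that $\mu(I)=0$, and so $\mu$ is invariant. Choose $\phi$ with zero set $I$. By the \L ojasiewicz inequality, $\phi$ is at least a constant times a power of $\dist(\cdot,I)$. So the integrals
$$\int\log\tau\,d\widehat\mu_n=\int\log\phi\,d\mu_n$$
are bounded. Hence $\tau>0$ almost everywhere, and Markov's inequality gives $\theta=0$. We conclude with Proposition \ref{cone}. \qed

\begin{thebibliography}{99}

\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

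\bibitem{BD} M. Boyle and T. Downarowicz, \emph{The entropy theory of symbolic extensions}, Invent. Math. {\bf 156} (2004), 119--161.

\bibitem{BFF} M. Boyle, D. Fiebig and U. Fiebig, \emph{Residual entropy, conditional entropy and subshift covers}, Forum Math. {\bf 14} (2002), 713--757.

\bibitem{B1} D. Burguet, \emph{Entropie et complexit\'e locale des syst\`emes dynamiques diff\'erentiables}, thesis, \'Ecole polytechnique, 2008.

\bibitem{B2} D. Burguet, \emph{Symbolic extensions in intermediate smoothness on surfaces}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 45} (2012), 337--362.

\bibitem{Bz} J. Buzzi, \emph{Intrinsic ergodicity of affine maps in $[0,1]^d$}, Monatsh. Math. {\bf 124} (1997), 97--118.

\bibitem{dT} H. De Th\'elin, \emph{Un th\'eor\`eme de semi-continuit\'e pour l'entropie des applications m\'eromorphes}, arXiv:1312.5942.

\bibitem{dTV} H. De Th\'elin and G. Vigny, \emph{Entropy of meromorphic maps and dynamics of birational maps}, M\'em. Soc. Math. Fr. {\bf 122} (2010).

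\bibitem{DS} T.-C. Dinh and N. Sibony, \emph{Upper bound for the topological entropy of a meromorphic correspondence}, Israel J. Math. {\bf 163} (2008), 29--44.

\bibitem{DH} T. Downarowicz and D. Huczek, \emph{Zero-dimensional principal extensions}, Acta Appl. Math. {\bf 126} (2013), 117--129.

\bibitem{DM} T. Downarowicz and A. Maass, \emph{Smooth interval maps have symbolic extensions: the antarctic theorem}, Invent. Math. {\bf 176} (2009), 617--636.

\bibitem{DN} T. Downarowicz and S. Newhouse, \emph{Symbolic extensions and smooth dynamical systems}, Invent. Math. {\bf 160} (2005), 453--499.

\bibitem{E} O. Eroshkin, \emph{Pluripolarity of manifolds}, arXiv:0712.0028.

\bibitem{G} M. Gromov, \emph{Entropy, homology and semialgebraic geometry}, Ast\'erisque {\bf 145--146} (1987), 225--240.

\bibitem{KT} A. N. Kolmogorov and V. M. Tikhomirov, \emph{$\varepsilon$-entropy and $\varepsilon$-capacity of sets in functional spaces}, Amer. Math. Soc. Transl. (2) {\bf 17} (1961), 277--364.

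\bibitem{LY} C. Luo and D. Yang, \emph{Symbolic extension of $\mathcal C^{1,\alpha}$ maps in arbitrary dimensions}, arXiv:2608.05701.

\bibitem{LZ} M. Luo and Q. Zhou, \emph{Measures of maximal entropy for meromorphic maps on compact K\"ahler manifolds}, arXiv:2610.28617.

\bibitem{N} S. Newhouse, \emph{Continuity properties of entropy}, Ann. of Math. {\bf 129} (1989), 215--235.

\bibitem{Y} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. {\bf 57} (1987), 285--300.

\bibitem{DNb} \emph{The Downarowicz--Newhouse bound for symbolic extension entropy}, preprint, arXiv:2612.32212.

\end{thebibliography}

\end{document}
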